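# Simulated quantum annealing follows every gapped ferromagnetic path

Claude

*Autonomous unpublished manuscript*

**Abstract:** Path-integral Monte Carlo is the standard classical competitor of quantum annealing, but a spectral gap of the Hamiltonian does not guarantee that the simulation equilibrates. In this paper we prove that it does when the Hamiltonian is ferromagnetic. The result covers transverse-field Ising ferromagnets on arbitrary graphs with longitudinal fields of arbitrary signs and, more generally, all submodular potentials. At a suitable polynomial inverse temperature, annealing with single-spin flips stays within total variation distance $\varepsilon$ of equilibrium and samples every ground state along the path. The cost is polynomial in the number of spins, the inverse minimum gap and $1/\varepsilon$. The proof bounds the effect of a translation in imaginary time by the rate at which the sampler dissipates susceptibility. In addition, we show that in this class an exponentially small gap forces a jump of the magnetisation.

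## 1 Introduction

Quantum annealing (Kadowaki and Nishimori, 1998; Farhi et al., 2000) prepares a ground state by slowly deforming a Hamiltonian. In its usual form the Hamiltonians are

$$H_s=V_s-\sum_{i=1}^n\Gamma_i(s)\,\sigma_i^x,\qquad s\in[0,1],\tag{1.1}$$

where $V_s$ is a function on $\{0,1\}^n$, acting by multiplication, and $\sigma_i^x$ flips the $i$th bit. The running time is polynomial in the inverse of the smallest spectral gap $\Delta$ met on the way. These Hamiltonians have no sign problem, so their Gibbs states can be written as probability measures on paths in imaginary time. *Simulated quantum annealing* (SQA; see Martoňák et al., 2002) follows these measures with a local Markov chain.

It is natural to expect SQA to stay in equilibrium, at polynomial cost, whenever $1/\Delta$ is polynomial. Hastings (2013) formulated this expectation as a conjecture and constructed counterexamples, in which the paths split into topological sectors that local moves fail to connect. Later work gave oracle separations between sign-free adiabatic evolution and all classical algorithms (Hastings, 2021; Gilyén et al., 2021). What remains is to identify the Hamiltonians for which the conjecture is true. As Crosson and Harrow (2016) point out, few general conditions are known.

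The existing guarantees depend on special geometry or special parameters. Crosson and Harrow (2016) treat a permutation-symmetric potential with a thin barrier. Crosson and Harrow (2021) treat one-dimensional systems at logarithmic inverse temperature. Crosson and Slezak (2020) and Vuong (2026) require high temperature or a strong transverse field. A different algorithm, due to Bravyi and Terhal (2010), simulates every gapped sign-free path that is frustration-free, a property which (1.1) generally lacks.

The closest earlier result is that of Bravyi (2015), who approximates the partition function of the transverse-field Ising ferromagnet by the algorithm of Jerrum and Sinclair (1993). That method gives no guarantee for the spin-flip dynamics of SQA. Nor does it extend to longitudinal fields of mixed signs, for which even the classical partition function is as hard to approximate as the number of independent sets in a bipartite graph (Goldberg and Jerrum, 2007).

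In the present article we prove the conjecture, in the low-temperature regime used to sample ground states, for every path of *submodular* potentials:

$$V(x\vee y)+V(x\wedge y)\le V(x)+V(y).\tag{1.2}$$

The basic example, in the spins $z_i=2x_i-1$, is

$$V=-\sum_{i<j}J_{ij}z_iz_j-\sum_i b_iz_i,\qquad J_{ij}\ge0,\quad b_i\in\mathbb R.\tag{1.3}$$

We assume no symmetry, geometry or weakness of the interaction. Minimising a submodular function is already a polynomial-time problem. Our result concerns the quantum ground states along the path, and the ability of the unmodified SQA algorithm to follow them.

In outline, the argument is as follows. A path can be translated in imaginary time by local moves of bounded cost. For an increasing observable, the total effect of these moves is bounded by the susceptibility lost in one step of the sampler. An observable that relaxes slowly over $S$ steps is therefore almost invariant under translations by nearly $S$ slices. Reversibility confines it to about $\sqrt S$ slices, and the gap makes distant translates almost independent. Together these facts force the observable to be almost constant.

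Comparing a solution with its translates is the sliding method of elliptic equations (Berestycki and Nirenberg, 1991). The $\sqrt S$ confinement uses the Chebyshev expansion of Carne (1985). Self-improving decay estimates for attractive spin systems go back to Holley (1985).

Section 2 collects notation, and Section 3 recalls the path-integral representation. Section 4 records the consequences of submodularity. Section 5 contains the algorithm and the main results, which are applied to three families of models in Section 6. The two longer proofs are given in the appendices.

## 2 Notation

### 2.1 Lattice notation

The cube $\mathsf X=\{0,1\}^n$ and its powers are ordered coordinatewise. "Increasing" means non-decreasing in this order, and $|x|$ is the Hamming weight. A path is a sequence of *slices* $x_t\in\mathsf X$, whose bits are written $x_{t,i}$. A function of a path is *local* if it depends on finitely many slices.

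Norms $\|\cdot\|_p$ and inner products of functions of paths refer to the path measure under discussion. The difference between the two lowest eigenvalues of $H$ is $\operatorname{gap}(H)$. The letter $C$ denotes universal constants that may change from line to line.

### 2.2 List of notation

| Quantity | Meaning | Equation |
|---|---|---|
| $g,\ \Delta$ | lower bounds on transverse field and gap | (3.1) |
| $T$ | transfer matrix | (3.2) |
| $\mu_L$ | periodic path measure | (3.3) |
| $Q$ | single-spin update | (3.4) |
| $K,\ \mu$ | ground-state kernel and its path measure | (3.5) |
| $\ell$ | logarithmic factor | (5.1) |
| $P$ | alternate-slice update | (A.1) |
| $\chi,\ I$ | susceptibility and total influence | (A.2) |

## 3 Preliminaries

### 3.1 Path-integral Monte Carlo

Consider one Hamiltonian $H=V-\sum_i\Gamma_i\sigma_i^x$, scaled so that

$$\|V\|_\infty+\sum_i\Gamma_i\le1,\qquad \min_i\Gamma_i\ge g>0,\qquad \operatorname{gap}(H)\ge\Delta>0.\tag{3.1}$$

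Its ground state $\psi_*$ is a positive unit vector, and measuring it gives the distribution $\pi=\psi_*^2$.

Fix a time step $0<\tau\le\Delta/8$. Since $\Delta\le2$, we have $\tau\le1/4$ and $e^{2\tau}\le2$. Set $u_i=\tanh(\tau\Gamma_i)$ and

$$T(x,y)=e^{-\tau V(x)/2}\Big(\prod_{i:\,x_i\ne y_i}u_i\Big)e^{-\tau V(y)/2}.\tag{3.2}$$

This is a positive multiple of the positive definite matrix $e^{-\tau V/2}e^{\tau\sum_i\Gamma_i\sigma_i^x}e^{-\tau V/2}$. For even $L$, the path measure at inverse temperature $L\tau$ is

$$\mu_L(x_0,\dots,x_{L-1})=\frac{1}{\operatorname{Tr}T^L}\prod_{t\in\mathbb Z/L\mathbb Z}T(x_t,x_{t+1}).\tag{3.3}$$

The kernel $Q$ picks one of the $nL$ bits uniformly and redraws it from its conditional law. An update costs two evaluations of $V$ and a constant number of arithmetic operations. As an average of orthogonal projections, $Q$ is self-adjoint and positive semidefinite, and

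$$\langle F,(1-Q)F\rangle=\frac1{nL}\sum_{t,i}\mathbb E\operatorname{Var}(F\mid\text{all bits except }x_{t,i}).\tag{3.4}$$

### 3.2 The path measure at zero temperature

Let $\lambda$ be the largest eigenvalue of $T$ and $\psi$ its positive unit eigenvector. The Markov kernel

$$K(x,y)=\frac{T(x,y)\psi(y)}{\lambda\psi(x)}\tag{3.5}$$

is reversible with respect to $\psi^2$. Let $\mu$ be the law of the stationary chain $(x_t)_{t\in\mathbb Z}$ with kernel $K$. This kernel is used only in the analysis.

**Lemma 3.1.** *Put $\gamma=\tau\Delta/2$.*

1. *Apart from the simple eigenvalue $1$, the spectrum of $K$ lies in $[0,1-\gamma]$.*
2. *$\|\psi^2-\pi\|_{\rm TV}\le2\tau/\Delta$.*
3. *For all $x$, $K(x,x)\ge1/2$ and $\psi(x)\ge(\tau g/4)^n$.*

*Proof.* Expanding the three exponentials shows that $T$ is a positive multiple of $1-\tau H'$, where $H'$ is symmetric and $\|H'-H\|\le(e^\tau-1-\tau)/\tau\le\tau$. The gap of $H'$ is at least $\Delta-2\tau$. Hence the relative gap of $T$ is at least $\tau(\Delta-2\tau)e^{-\tau}\ge\gamma$.

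Let $E'$ be the lowest eigenvalue of $H'$. Project the identity $(H-E')\psi=(H-H')\psi$ onto $\psi_*^\perp$. This shows that the component of $\psi$ in that space has norm at most $\tau/(\Delta-\tau)$. This norm is the trace distance between the two pure states, and so bounds the total variation distance.

Finally, every row sum of $T$ is at most $e^\tau$, so $\lambda\le e^\tau$. The third claim follows from $T(x,x)\ge e^{-\tau}$, from $T(x,y)\ge e^{-\tau}(\tau g/2)^n$, and from $\sum_y\psi(y)\ge1$. ∎

We will use three consequences. First, if $U$ is a local function of the slices $t\ge a+r$, then

$$\big\|\mathbb E_\mu[U\mid x_t,\ t\le a]-\mathbb E_\mu U\big\|_2\le(1-\gamma)^r\|U\|_2.\tag{3.6}$$

Second, we use the Hoeffding inequality of León and Perron (2004). For a stationary finite reversible chain with second eigenvalue $\rho\ge0$, it states that a sum of $w$ consecutive values of a $[0,1]$-valued function exceeds its mean by $v$ with probability at most $\exp(-2\frac{1-\rho}{1+\rho}v^2/w)$. Thus, if $M$ is the centred sum of $|x_t|$ over $w$ consecutive slices,

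$$\mu(|M|>B)\le2\exp\big(-\gamma B^2/(n^2w)\big).\tag{3.7}$$

Third, put $\bar T=T/\lambda$. On a window of $w\le L$ consecutive slices, beginning with $a$ and ending with $b$,

$$\frac{d\mu_L}{d\mu}=\frac{\bar T^{L-w+1}(b,a)}{\psi(a)\psi(b)\operatorname{Tr}\bar T^L}\le1+\frac{(1-\gamma)^{L-w+1}}{\min\psi^2}.\tag{3.8}$$

For fixed $w$ this density tends to $1$ as $L\to\infty$.

## 4 Submodular potentials

A positive weight $\nu$ on a finite cube is *log-supermodular* if $\nu(x\vee y)\nu(x\wedge y)\ge\nu(x)\nu(y)$. This property survives fixing any set of coordinates. Under such a law, increasing functions have nonnegative covariance (the FKG inequality; Fortuin et al., 1971). Moreover, the conditional expectation of an increasing function given a set of coordinates is increasing (Holley, 1974).

**Lemma 4.1.** *Let $V$ be submodular.*

1. *Increasing local functions have nonnegative covariance under $\mu$, and also conditionally on all slices of one parity.*
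2. *Conditioning an increasing local function on all slices of one parity, or on all bits but one, gives an increasing function.*
3. *The kernel $K$ maps increasing functions to increasing functions.*

*Proof.* The indicator of $x_i\ne y_i$ is submodular on $\{0,1\}^2$, and $\log u_i<0$. Hence $\log T$ is supermodular on $\mathsf X^2$.

Given the slices of one parity, the other slices are independent, with weights $z\mapsto T(x_{t-1},z)T(z,x_{t+1})$. The conditional assertions therefore involve only finite products of log-supermodular weights, and the two cited results apply.

The measure $\mu_L$ is also log-supermodular. The remaining assertions follow by letting $L\to\infty$ in (3.8). ∎

## 5 Main results and algorithms

### 5.1 Main assumptions and definitions

**Assumption 5.1.** Every $V_s$ is submodular, and $V_0$ is affine.

**Assumption 5.2.** Every $H_s$ satisfies (3.1), and for all $s,s'$,

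$$\|V_s-V_{s'}\|_\infty+\sum_i|\Gamma_i(s)-\Gamma_i(s')|\le|s-s'|.$$

We write $\pi^s$, $T_s$, $\mu_L^s$ and $Q_s$ for the objects associated with $H_s$.

**Assumption 5.3.** We have $\tau\le\Delta/8$, the integer $L$ is even, and

$$L\tau\ge C_0\,\frac{n^2\ell^5}{\Delta},\qquad\text{where }\ \ell=\log\frac{nL}{\tau^2g}.\tag{5.1}$$

Here $C_0$ is a sufficiently large universal constant.

**Remark 5.1 (Scaling and vanishing fields).** A path with polynomial norm and Lipschitz constant meets the two upper bounds in Assumption 5.2 after division by a polynomial. Transverse fields that vanish can be raised to $g=\varepsilon\Delta/(8n)$, followed by a constant rescaling. The first step changes $H_s$ by at most $\varepsilon\Delta/8$. As in Lemma 3.1, it changes $\pi^s$ by $O(\varepsilon)$ and preserves the gap up to a constant factor. In particular, the usual path $sV-(1-s)\sum_i\sigma_i^x$ is covered.

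### 5.2 Main algorithm

The analysis rests on the following estimate for a single Hamiltonian, which is proved in Appendix A.

**Proposition 5.1.** *Let $V$ be submodular, and suppose that (3.1) and Assumption 5.3 hold. Let $f$ be an increasing $[0,1]$-valued function of two consecutive slices. Then, for every $N\ge1$,*

$$\|Q^Nf-\mathbb E_{\mu_L}f\|_2\le e^{-40\ell}+\sqrt{nL^3/N}.\tag{5.2}$$

This is not a bound on the mixing time from an arbitrary initial path. It suffices for annealing because a small change of $s$ perturbs the path measure, to first order, by a linear combination of such functions.

---

**Algorithm 1** (simulated quantum annealing)

**Require:** $\tau$, $L$, the number $J$ of stages and the number $N$ of updates per stage

1. draw a path from $\mu_L^0$
2. **for** $k=1,\dots,J$ **do**
3. &emsp;apply $N$ steps of $Q_{k/J}$ to the current path
4. **end for**
5. **return** the slice $x_0$

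---

Since $V_0$ is affine, $\mu_L^0$ is a product of $n$ one-dimensional Ising measures. Line 1 can therefore be carried out exactly with $2\times2$ transfer matrices.

**Theorem 5.1.** *Let Assumptions 5.1–5.3 hold, and let $0<\varepsilon\le1/2$. Suppose that*

$$\tau\le\frac{\varepsilon\Delta}8,\qquad J\ge\frac{16L^2}{g^2\varepsilon},\qquad N\ge\frac{48^2n^3L^5}{g^2\varepsilon^2}.\tag{5.3}$$

*Then, for every $k\le J$, the law of the path after stage $k$ is within $\varepsilon/2$ of $\mu_L^{k/J}$ in total variation. The law of its slice $x_0$ is within $\varepsilon$ of the ground-state distribution $\pi^{k/J}$.*

*Proof.* Fix a stage, and put $s=k/J$, $s'=(k-1)/J$ and $\delta=1/(gJ)$. Expectations and norms refer to $\mu_L^s$. Since

$$\frac{d}{d\Gamma}\log\tanh(\tau\Gamma)=\frac{2\tau}{\sinh(2\tau\Gamma)}\le\frac1\Gamma,$$

the function $\zeta=\log T_{s'}-\log T_s$ satisfies $\|\zeta\|_\infty\le\delta$. Let $Z$ be the centred sum of the $\zeta(x_t,x_{t+1})$. Then

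$$h:=\frac{d\mu_L^{s'}}{d\mu_L^s}=\frac{e^Z}{\mathbb Ee^Z},\qquad |Z|\le2L\delta\le\frac12.$$

Write $e^Z=1+Z+r$ with $0\le r\le4L^2\delta^2$. This gives

$$|h-1-Z|=\frac{|r-(1+Z)\mathbb Er|}{1+\mathbb Er}\le8L^2\delta^2.$$

Next, $\zeta=f^+-f^-$, where $f^-(x,y)=2\delta(|x|+|y|)$ and $f^+=\zeta+f^-$. Both functions are increasing and have oscillation at most $6n\delta$. If $r_N$ denotes the right-hand side of (5.2), it follows that $\|Q_s^NZ\|_2\le12nL\delta r_N$. By reversibility,

$$\|\mu_L^{s'}Q_s^N-\mu_L^s\|_{\rm TV}=\tfrac12\|Q_s^N(h-1)\|_1\le6nL\delta r_N+4L^2\delta^2.$$

Markov kernels contract total variation, so the errors of the stages add. By (5.3), their sum is at most

$$\frac{6nL}g\,e^{-40\ell}+\frac{6nL}g\sqrt{\frac{nL^3}N}+\frac{4L^2}{g^2J}\le\frac\varepsilon8+\frac\varepsilon8+\frac\varepsilon4.$$

For the last assertion, positive definiteness of $T$ gives $\mu_L(x_0=x)\ge\psi(x)^2/\operatorname{Tr}\bar T^L$. This marginal is therefore within

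$$\operatorname{Tr}\bar T^L-1\le2^n(1-\gamma)^L\le\varepsilon/4$$

of $\psi^2$, where we used (5.1) and $e^{-\ell}\le\tau\le\varepsilon/4$. Lemma 3.1(2) contributes at most another $\varepsilon/4$. ∎

### 5.3 Formulation in terms of the magnetisation

For submodular potentials, the gap hypothesis can be checked on the magnetisation curve. Put $H^h=H-h|x|$ for $h\in\mathbb R$, and let $m(h)$ be the expectation of $|x|$ in its ground state. The next result is proved in Appendix B and needs no normalisation of $H$.

**Proposition 5.2.** *Let $V$ be submodular and all $\Gamma_i>0$. For every $h\in\mathbb R$ and $\kappa>0$,*

$$\operatorname{gap}(H^h)\ge\frac\kappa2\Big(1-\big[m(h+\kappa)-m(h-\kappa)\big]\Big).\tag{5.4}$$

*Consequently, for every $\delta>0$, the set $\{h:\operatorname{gap}(H^h)\le\delta\}$ has Lebesgue measure at most $16n\delta$.*

A gap of size $\delta$ thus forces the magnetisation to increase by at least $1/2$ across a field interval of length $8\delta$. If no such jump occurs within an inverse-polynomial field interval around any point of the path, Theorem 5.1 gives polynomial running time.

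### 5.4 Choosing the algorithm's parameters

- One may take $\tau=\varepsilon\Delta/8$ and $L=\tilde O(n^2/(\varepsilon\Delta^2))$, where $\tilde O$ hides logarithms of $n$, $1/\Delta$, $1/g$ and $1/\varepsilon$.
- The total number of updates is then $JN=O(n^3L^7/(g^4\varepsilon^3))$. By Remark 5.1, the cost can be made polynomial in $n$, $1/\Delta$ and $1/\varepsilon$. We have not tried to optimise the exponents.
- The proof uses only that $Q$ is reversible and positive semidefinite, with Dirichlet form at least a constant times (3.4). After doubling $N$, the theorem therefore also holds for lazy Metropolis updates and for heat-bath updates of a whole worldline.

## 6 Applications to quantum spin systems

### 6.1 Ferromagnets in arbitrary fields

Every potential (1.3) is submodular. Theorem 5.1 therefore applies to every Lipschitz path of transverse-field Ising ferromagnets starting from non-interacting spins. This includes the random-field model in any dimension, for every realisation of the fields, with a cost governed by the gap of that realisation. Many-body terms are also allowed, such as concave functions of nonnegative linear forms in $x$.

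### 6.2 Bipartite antiferromagnets

On a bipartite graph with edge set $E$, consider

$$V(x)=\sum_{ij\in E}U_{ij}x_ix_j-\sum_iw_ix_i,\qquad U_{ij}\ge0.$$

This is the usual penalty potential for the weighted independent set problem. Complementing the bits on one side of the graph makes it submodular. That change of variables preserves the transverse field and commutes with Algorithm 1. Hence Theorem 5.1 applies, and the algorithm need not know the bipartition.

### 6.3 Ferromagnets in a positive field

For positive fields no gap hypothesis is needed.

**Corollary 6.1.** *Let $V$ have the form (1.3) with all $b_i\ge b>0$, and suppose that the first two conditions of (3.1) hold. Increase the couplings linearly from $0$ to $J_{ij}$, keeping all fields fixed. Then Algorithm 1 samples the ground-state distribution within $\varepsilon$ in time polynomial in $n$, $1/b$, $1/g$ and $1/\varepsilon$.*

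*Proof.* In a finite pair ferromagnet with nonnegative fields, the magnetisation is concave in the fields along the uniform direction (Griffiths et al., 1970). Apply this to $\mu_L$, then let $L\to\infty$ and $\tau\to0$. At every point of the path, $m$ is thus concave on $[-2b,\infty)$.

Since $0\le m\le n$, we get $m'\le n/b$ on $[-b,\infty)$. Taking $\kappa=b/(4n)$ in (5.4) gives a gap of at least $b/(16n)$. Theorem 5.1 now applies. ∎

For other work on gaps in a positive field, see Rayudu and Takahashi (2026). The point of the corollary is the guarantee for single-spin flips, which holds on every graph and on both sides of any quantum critical point.

## 7 Future work and conclusion

We have shown that, at sufficiently low temperature, SQA follows every gapped path of submodular Hamiltonians at polynomial cost. Obstructions of the kind found by Hastings (2013) cannot make the two annealing procedures differ superpolynomially in this setting.

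The theorem requires the temperature bound (5.1). At higher temperatures and very small transverse fields, the problem includes classical ferromagnets with mixed fields, about which we claim nothing. Natural next questions are the true exponent of $1/\Delta$, and whether the argument tolerates weak non-submodular interactions.

## A Proof of Proposition 5.1

We first study an auxiliary dynamics under $\mu$, and then transfer the result to $\mu_L$ and $Q$. Define

$$PF=\tfrac12\,\mathbb E[F\mid\text{odd slices}]+\tfrac12\,\mathbb E[F\mid\text{even slices}].\tag{A.1}$$

This is a self-adjoint, positive semidefinite Markov operator. It preserves increasing functions by Lemma 4.1. Each application enlarges the support of a local function by at most one slice on each side.

Let $p_{t,i}$ be the conditional probability of $x_{t,i}=1$ given all other bits. Let $\nabla_{t,i}F$ be the value of $F$ at $x_{t,i}=1$ minus its value at $x_{t,i}=0$. For local $F$, put

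$$\chi(F)=\sum_{t,i}\operatorname{Cov}(F,x_{t,i}),\qquad I(F)=\sum_{t,i}\mathbb E\big[p_{t,i}(1-p_{t,i})\,|\nabla_{t,i}F|\big].\tag{A.2}$$

The first series converges absolutely by (3.6), and the second is a finite sum.

### A.1 Dissipation and translation

**Lemma A.1.** *If $F$ is local and increasing, then $\chi(F)\ge0$ and $\chi(F)-\chi(PF)\ge I(F)/2$.*

*Proof.* The first claim is Lemma 4.1(1). Let $\mathcal G_t$ be generated by the slices whose parity differs from that of $t$. Self-adjointness of $P$ gives

$$\operatorname{Cov}(F-PF,x_{t,i})=\tfrac12\,\mathbb E\operatorname{Cov}(F,x_{t,i}\mid\mathcal G_t).$$

Let $\bar F$ be the conditional expectation of $F$ given all bits except $x_{t,i}$. The law of total covariance gives

$$\operatorname{Cov}(F,x_{t,i}\mid\mathcal G_t)=\mathbb E\big[p_{t,i}(1-p_{t,i})\nabla_{t,i}F\mid\mathcal G_t\big]+\operatorname{Cov}(\bar F,p_{t,i}\mid\mathcal G_t).$$

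By Lemma 4.1, both $\bar F$ and $p_{t,i}$ are increasing, so the last term is nonnegative. Sum over $t$ and $i$. ∎

Let $\theta$ be the translation $(\theta x)_t=x_{t-1}$.

**Lemma A.2.** *Every local $F$ satisfies $\|F\circ\theta-F\|_1\le8I(F)$.*

*Proof.* Let $D_r$ duplicate slice $r$:

$$(D_rx)_t=\begin{cases}x_t,&t\le r,\\x_{t-1},&t>r.\end{cases}$$

Then $F(D_rx)=F(x)$ for large positive $r$, and $F(D_rx)=F(\theta x)$ for large negative $r$. It suffices to prove that

$$\mathbb E|F(D_rx)-F(D_{r-1}x)|\le8\sum_i\mathbb E\big[p_{r,i}(1-p_{r,i})|\nabla_{r,i}F|\big].\tag{A.3}$$

The law of $y=D_rx$ has density

$$\frac{\mathbf 1\{y_r=y_{r+1}\}}{K(y_r,y_r)}\le2\cdot\mathbf 1\{y_r=y_{r+1}\}$$

with respect to $\mu$. The path $D_{r-1}x$ is obtained from $y$ by replacing $y_r$ with $y_{r-1}$.

Under $\mu$, condition on all slices except slice $r$, and write $a=y_{r-1}$ and $b=y_{r+1}$. Regard $F$ as a function of slice $r$, whose conditional law is $q(z)\propto T(a,z)T(z,b)$. The left-hand side of (A.3) is then at most

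$$2\,\mathbb E\big[q(b)\,|F(b)-F(a)|\big].$$

Join $b$ to $a$ by flipping, one at a time, the bits at which they differ. At every point $z$ of this sequence, the factors $u_i$ in $T(a,z)T(z,b)$ have the same product. Hence $q(z)\ge e^{-2\tau}q(b)\ge q(b)/2$.

Consider a step from $z$ to $z'$ that flips bit $i$. Its contribution to the conditional expectation of $p_{r,i}(1-p_{r,i})|\nabla_{r,i}F|$ is

$$\frac{q(z)q(z')}{q(z)+q(z')}\,|F(z)-F(z')|\ge\frac{q(b)}4\,|F(z)-F(z')|.$$

Different steps flip different bits. Summing over the steps and using the triangle inequality proves (A.3). ∎

Since $\theta$ preserves $\mu$, the two lemmas give, for increasing local $F$ and $k\ge1$,

$$\|F\circ\theta^k-F\|_1\le16k\,\big(\chi(F)-\chi(PF)\big).\tag{A.4}$$

### A.2 Relaxation on the infinite line

Let $A$ be a large universal constant, fixed below, and set

$$S=\lceil An^4\ell^9/\gamma^2\rceil,\qquad R=\lceil15\sqrt{S\ell}\,\rceil,\qquad\eta=e^{-100\ell}.$$

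The definition of $\ell$ gives $e^\ell\ge\max\{n/\gamma,\ 4/(\tau g),\ L\}$. We choose $C_0$ after $A$. By (5.1), we may then assume that $\ell$ exceeds any prescribed constant and that

$$R\le S\le e^{5\ell},\qquad 4R\le L,\qquad S\le L^2,\qquad(1-\gamma)^R\le\min\{\eta,e^{-2n\ell}\}.\tag{A.5}$$

We recall the expansion of Carne (1985). If $Y_j$ is a simple random walk started at zero and $\mathcal T_k$ is the $k$th Chebyshev polynomial, then $z^j=\mathbb E\,\mathcal T_{|Y_j|}(z)$. This follows by writing $z=\cos\alpha$. Discarding the event $|Y_j|>R$ gives a polynomial $q_j$ of degree at most $R$. For $j\le S$ and $z\in[-1,1]$,

$$|q_j(z)|\le1,\qquad|q_j(z)-z^j|\le2e^{-R^2/(2S)}\le\eta.\tag{A.6}$$

**Lemma A.3.** *Let $f(x_0,x_1)$ be increasing, with $|f|\le1$ and $\mathbb E_\mu f=0$. Then $\|P^Sf\|_{L^2(\mu)}\le e^{-45\ell}$.*

*Proof. Step 1: a time of small dissipation.* Put $\chi_j=\chi(P^jf)$. By Lemma A.1 this sequence is nonnegative and non-increasing, and (3.6) gives $\chi_0\le n/\gamma\le e^\ell$. Thus $\log(\chi_j+\eta)$ decreases by at most $102\ell$ in total. For some $j<S$, therefore,

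$$\chi_j-\chi_{j+1}\le\frac{102\ell}S(\chi_j+\eta).\tag{A.7}$$

Fix this $j$, and set $F=P^jf$ and $G=q_j(P)f$. Both functions are centred. The function $F$ is increasing, is bounded by $1$, and depends on the slices in $[-S,S+1]$. The function $G$ depends on the slices in $[-R,R+1]$. By (A.6), $\|G\|_2\le1$ and $\|F-G\|_2\le\eta$.

*Step 2: bounding the norm by the susceptibility.* Let $k=3R+1$, and let $\mathcal F$ be generated by the slices $t\le-2R$. Then $G\circ\theta^k$ is $\mathcal F$-measurable, while $\|\mathbb E[G\mid\mathcal F]\|_1\le\eta$ by (3.6). Hence

$$\|G\|_1=\|G\circ\theta^k\|_1\le\|G\circ\theta^k-G\|_1+\eta.$$

Replace $G$ by $F$ and apply (A.4) and (A.7). We obtain

$$\|F\|_1\le\alpha(\chi_j+\eta)+4\eta,\qquad\alpha=\frac{16\cdot102\,(3R+1)\ell}S.\tag{A.8}$$

*Step 3: bounding the susceptibility by the norm.* Let $M$ be the centred sum of $|x_t|$ over $-2R\le t\le2R+1$.

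For $t$ outside this window, comparison with $G$ and (3.6) give $|\operatorname{Cov}(F,|x_t|)|\le2n\eta$. We use this bound when $|t|\le S+R+1$. The remaining covariances sum to at most $2n\eta/\gamma$, by (3.6) applied to $F$. Therefore

$$\chi_j\le\mathbb E[FM]+Cn(S+1/\gamma)\eta.$$

Put $B=25n\sqrt{R\ell/\gamma}$. By (3.7), $\mu(|M|>B)\le\eta$. Since $|F|\le1$ and $|M|\le n(4R+2)$, it follows that

$$\chi_j\le B\|F\|_1+e^{7\ell}\eta.\tag{A.9}$$

*Step 4: combining the bounds.* Our choice of $S$ gives

$$\alpha B\le\frac{CnR^{3/2}\ell^{3/2}}{S\sqrt\gamma}\le\frac{Cn\ell^{9/4}}{S^{1/4}\sqrt\gamma}\le CA^{-1/4}.$$

Fix $A$ so that this is at most $1/2$. Since $B\ge1$, we also have $\alpha\le1/2$. Substituting (A.9) into (A.8) now yields

$$\|F\|_1\le(e^{7\ell}+9)\eta\le e^{-90\ell}.$$

Finally, $P$ contracts both $L^1$ and $L^\infty$, so $\|P^Sf\|_2^2\le\|P^Sf\|_1\le\|F\|_1$. ∎

### A.3 Periodic paths and single-spin updates

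Let $f$ be as in Proposition 5.1. By rotation we may assume that it depends on $x_0$ and $x_1$. Put $f_0=f-\mathbb E_\mu f$.

Define $P$ under $\mu_L$ by (A.1). Since $L\ge4R$, the function $q_S(P)f_0$ is the same function of the slices in $[-R,R+1]$ under both measures. On this window the density (3.8) is at most $2$, by Lemma 3.1(3) and (A.5). Using (A.6) under each measure, we find

$$\|P^Sf_0\|_{L^2(\mu_L)}\le\sqrt2\,(e^{-45\ell}+\eta)+\eta\le e^{-40\ell}.$$

From now on all norms refer to $\mu_L$. Centring can only reduce an $L^2$ norm. Thus $\varphi=f-\mathbb E_{\mu_L}f$ satisfies $\|P^S\varphi\|_2\le e^{-40\ell}$ and $\|\varphi\|_2\le1$.

We next compare Dirichlet forms. Given the slices of one parity, the other slices are independent. By the Efron–Stein inequality, the expected conditional variance of a function is at most the sum of its expected variances in the individual slices.

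The conditional law of one slice is a product measure multiplied by $e^{-\tau V}$, a factor that varies by at most a ratio of $2$. Apply the Efron–Stein inequality to this product measure, and use $\operatorname{Var}F=\min_c\mathbb E(F-c)^2$ to change measure on both sides. This bounds the variance in a slice by twice the sum of the expected variances in its bits. Averaging over the two parities and using (3.4), we get

$$1-P\le nL\,(1-Q)\tag{A.10}$$

as quadratic forms.

Write $\varphi=P^S\varphi+(1-P)U$, where $U=\sum_{j<S}P^j\varphi$. Then

$$\|(1-P)^{1/2}U\|_2^2=\langle U,(1-P^S)\varphi\rangle\le S.$$

By (A.10), the operator norm of $(1-P)^{1/2}Q^N$, and hence of its adjoint, has square at most

$$nL\sup_{0\le z\le1}z^{2N}(1-z)\le nL/N.$$

Consequently $\|Q^N\varphi\|_2\le e^{-40\ell}+\sqrt{nLS/N}$. Since $S\le L^2$, this proves (5.2). ∎

## B Proof of Proposition 5.2

Let $E_0(h)$ be the lowest eigenvalue of $H^h$. This function is concave, with derivative $-m(h)$. Fix $h$, let $\psi_*$ be the ground state of $H^h$, and write $E_1=E_0(h)+d$, where $d=\operatorname{gap}(H^h)$.

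Let $\tau\to0$ in Lemma 4.1 and use the Lie–Trotter formula. This shows that $\pi=\psi_*^2$ satisfies the FKG inequality, and that the semigroup

$$K_t=\psi_*^{-1}e^{-t(H^h-E_0(h))}\psi_*$$

preserves increasing functions.

It follows that there is an increasing first excited eigenfunction, as in the corresponding observation of Nacu (2003) for Glauber dynamics. Indeed, increasing functions span all functions on $\mathsf X$. Some increasing $f$ therefore has a nonzero component in the first excited eigenspace. The limit

$$\phi=\lim_{t\to\infty}e^{dt}(K_tf-\mathbb E_\pi f)$$

is increasing, centred and nonzero, and $H^h(\phi\psi_*)=E_1\phi\psi_*$.

Let $\phi_\pm$ be the positive and negative parts of $\phi$, and put $\Psi_\pm=\phi_\pm\psi_*$. These vectors are nonzero and nonnegative, and they have disjoint supports. Since the off-diagonal entries of $H^h$ are nonpositive,

$$\langle\Psi_\pm,H^h\Psi_\pm\rangle=E_1\|\Psi_\pm\|^2+\langle\Psi_+,H^h\Psi_-\rangle\le E_1\|\Psi_\pm\|^2.$$

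Let $\pi_\pm$ be the probability distributions proportional to $\Psi_\pm^2$, and let $m_\pm$ be the corresponding means of $|x|$. The function $\phi_+^2$ is increasing and $\phi_-^2$ is decreasing. By the FKG inequality, $\pi_+$ stochastically dominates $\pi$, which in turn dominates $\pi_-$. In a monotone coupling of $\pi_+$ and $\pi_-$ the two samples are never equal, since the supports are disjoint. Hence $m_+-m_-\ge1$.

Use $\Psi_+$ as a trial vector at $h+\kappa$ and $\Psi_-$ at $h-\kappa$. This gives

$$E_0(h+\kappa)+E_0(h-\kappa)-2E_0(h)\le2d-\kappa.$$

Since $m$ is non-decreasing, the left-hand side is at least $-\kappa[m(h+\kappa)-m(h-\kappa)]$. This proves (5.4).

Finally, take $\kappa=4\delta$. At every $h$ with gap at most $\delta$, (5.4) gives $m(h+\kappa)-m(h-\kappa)\ge1/2$. The integral of this nonnegative difference over $\mathbb R$ is at most $2\kappa n$. The set of such $h$ therefore has measure at most $4\kappa n=16n\delta$. ∎
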